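\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\cv}{c.v.}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\ee}{\mathbf e}

\title{Resonance widths and KAM curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the widths of most whispering gallery resonances of a slightly deformed dielectric disk, for almost every refractive index. They are exponentially small, and the exponent is the action of complex rays issued from a KAM curve. Exponential lower bounds on the resolvent follow, with no barrier and no symmetry.
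\end{abstract}

\maketitle
\addtocounter{section}{1}

We compute exponentially small resonance widths for a scattering problem which has no potential barrier and no symmetry, and whose rays need not be integrable. The waves are confined by KAM curves, and the analytic continuation of these curves gives the rate at which they escape.

The model is a dielectric cavity $\Omega=\{r<\rho(\theta)\}\subset\mathbb R^2$, $\rho=1+f$, with refractive index $1/\nu>1$:
\begin{equation}\label{e:P}
P=-\mu(x)^{-2}\Delta,\qquad \mu=1\ \text{ in }\Omega,\qquad \mu=\nu\ \text{ outside }\Omega .
\end{equation}
This operator is self-adjoint on $L^2(\mu^2dx)$ with domain $H^2$. Its \emph{resonances} are the poles of the continuation of $R(\lambda)=(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ from $\Im\lambda>0$ to $\Re\lambda>0$. We fix compact intervals $N\subset(0,1)$ and $I\subset(\max N,1)$, and take $\nu\in N$.

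When $f=0$, variables separate. Resonances near the real axis with angular momentum $\eta\Re\lambda$, $\eta\in I$, satisfy
\begin{equation}\label{e:disk}
-\Im\lambda\asymp e^{-2\Psi\Re\lambda},\qquad \Psi=\eta\operatorname{arccosh}(\eta/\nu)-\sqrt{\eta^2-\nu^2}.
\end{equation}
The number of those with $\Re\lambda\le\Lambda$ is asymptotic to $c_I\Lambda^2$, where $c_I=\frac1{2\pi}\int_I\sqrt{1-\eta^2}\,d\eta$.

Now let $f$ be small, analytic, and \emph{independent of $\lambda$}. The billiard in $\Omega$ has invariant curves labelled by their actions $\eta$ in a Cantor set $\cK$. Let $\sigma_\eta(\theta)$ be the eikonal of the corresponding rays, restricted to $\partial\Omega$, and put
\begin{equation}\label{e:W}
W_\eta(\varphi)=\cv_{\theta\in\mathbb C}\big(\sigma_\eta(\theta)-\nu\rho(\theta)\sin(\theta-\varphi)\big),
\end{equation}
where $\cv$ denotes a critical value specified in \S\ref{s:rays}. This is the action of the complex refracted ray which leaves in the real direction $\ee_\varphi=(-\sin\varphi,\cos\varphi)$.

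Theorem~\ref{t:1} in \S\ref{s:main} says the following. Given $\delta>0$, suppose that $f$ is small enough in a wide enough complex strip. Then for almost every $\nu$ and all large $\Lambda$, at least $(1-\delta)c_I\Lambda^2$ resonances with $\Re\lambda\le\Lambda$ are attached to invariant curves with $\eta\in I$ and satisfy
\begin{equation}\label{e:width}
-\Im\lambda\ \asymp\ \int_0^{2\pi}e^{-2\Re\lambda\,\Im W_\eta(\varphi)}\,d\varphi .
\end{equation}
The proof determines the width up to a factor $1+O(|\lambda|^{-\infty})$; see \eqref{e:exact}. Theorem~\ref{t:2} shows that the integrand in \eqref{e:width} is the emission pattern. It also gives, with $\chi$ and $\psi$ the indicator functions of $B(0,2)$ and of any fixed annulus outside it,
\begin{equation}\label{e:lower}
\|\chi R(\Re\lambda)\chi\|\ge\frac{c}{|\lambda|\,|\Im\lambda|},\qquad
\|\psi R(\Re\lambda)\chi\|\ge\frac{c}{|\lambda|\,|\Im\lambda|^{1/2}} .
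\end{equation}
For instance, for the quadrupole $\rho=1+t\cos2\theta$ with small fixed $t\neq0$, we obtain
\begin{equation}\label{e:quad}
-\Im\lambda\asymp|\lambda|^{-1/2}e^{-2\Psi_t\Re\lambda},\qquad
\Psi_t=\Psi-|t|(\nu^{-2}-1)\sqrt{\eta^2-\nu^2}+O(t^2).
\end{equation}
Thus the deformation shortens the lifetime by an exponentially large factor.

Exponential upper bounds on the resolvent are due to Burq \cite{Bu} and, for \eqref{e:P}, to Bellassoued \cite{Be}. Datchev--Dyatlov--Zworski \cite{DDZ} derived lower bounds of the form \eqref{e:lower} from resonances produced by a barrier or by separation of variables. For \eqref{e:P} exponential growth is known for the disk, see \cite{MS,BDM}, while for smooth strictly convex $\Omega$ Popov--Vodev \cite{PV} found resonances with $\Im\lambda=O(|\lambda|^{-\infty})$. In other analytic settings, KAM tori give quasimodes with errors $\exp(-c|\lambda|^{s})$ for some $s<1$, by Popov \cite{Po} and Cardoso--Popov \cite{CP}. The quasimode results bound widths from above only. Asymptotics of widths in several dimensions are known for states near the bottom of a well \cite{HS,FLM,GM}. We know of no earlier proof of a formula like \eqref{e:width} for tunneling from KAM tori across a dynamical barrier.

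The formula itself comes from physics. The use of complexified tori goes back to Wilkinson \cite{Wi}. Creagh \cite{Cr} and White--Creagh \cite{WC} predicted the emission and the widths of weakly deformed cavities from complex rays. There are two known objections to such predictions, surveyed by Shudo \cite{Sh}. First, KAM curves have natural boundaries; our hypothesis on $f$ keeps these far enough away. Second, a wave may escape faster by tunneling into the gaps between the curves \cite{BSU}. Our main task is to show that for most curves this route is negligible. We say nothing about the remaining proportion $\delta$ of resonances, or about the exceptional values of $\nu$.

The method is to expand waves in a Riesz basis of WKB states built on the KAM curves. In this basis the reflection operator is almost diagonal away from the gaps. A Combes--Thomas argument \cite{CT}, with a weight that is constant on the gaps, then turns polynomial separation of frequencies into exponential localization at a large rate. Reflection matrices were used to study tunneling by Doron--Frischat \cite{DF}. Separating frequencies by means of a parameter, and then counting, follows Gomes--Hassell \cite{GH}. The passage to true resonances in \S\ref{s:gen} is in the spirit of Tang--Zworski \cite{TZ}.

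\section{Complex rays and an explicit example}\label{s:rays}

Put $I_j=I+[-js_0,js_0]$, with $s_0>0$ so small that $I_4\subset(\max N,1)$. We use parameters $T$, $M$, $1/\gamma$, $a$, $1/\epsilon$, $1/h$. Each is large depending on $I,N,\delta$ and on those before it. Constants with a subscript, like $C_0$, depend only on $I$ and $N$; the constants $C,c$ do not depend on $\epsilon$ or $h$. Let $\TT_j=\{\theta\in\mathbb C/2\pi\ZZ:|\Im\theta|<ja\}$. We assume that
\begin{equation}\label{e:f}
f\text{ is holomorphic in }\TT_{100},\text{ real on the real axis, and }|f|\le\epsilon .
\end{equation}
We write $O_L(\epsilon)$ for a periodic holomorphic function of an angle, depending on $\eta$, whose supremum and Lipschitz constant in $\eta$ are at most $C\epsilon$. If it depends on $\nu$, or on the parameter $\tau$ of \S\ref{s:matrix}, we require this holomorphically for $\nu$ near $N$ and $|\tau|<4T$. Finally,
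\[
\alpha=\arccos\eta,\quad \xi=\sqrt{1-\eta^2},\quad
\beta=\operatorname{arccosh}(\eta/\nu),\quad \kappa=\sqrt{\eta^2-\nu^2}.
\]

Let $(\varphi,p)$ denote the line $\{r\cos(\theta-\varphi)=p\}$ with direction $\ee_\varphi$. In these coordinates the billiard map is exact symplectic. It differs by $O(\epsilon)$ from $(\varphi,p)\mapsto(\varphi+2\arccos p,p)$, holomorphically for $\varphi\in\TT_{99}$ and $p$ near $I_4$. We use the analytic KAM theorem in the following form; see \cite{Poe}, and \cite{LGJV} for maps.

\emph{For each $\omega$ with $\cos(\omega/2)\in I_3$ and $|\omega/2\pi-j/q|\ge\gamma q^{-3}$ for all $j\in\ZZ$, $q\ge1$, there is an invariant curve on which the map is conjugate to rotation by $\omega$. The conjugacy is $K_\omega(\vartheta)=(\vartheta,\cos(\omega/2))+O_L(\epsilon)$ on $\TT_{20}$, the Lipschitz variable being $\omega$.}

(The Lipschitz bound follows from the a posteriori theorem of \cite{LGJV} and local uniqueness: translated in $p$, $K_\omega$ solves the invariance equation for $\omega'$ with error $O(\epsilon|\omega-\omega'|)$.)

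Each curve is a graph $p=S_\eta'(\varphi)$, where $\eta=\cos(\omega/2)+O_L(\epsilon)$ is the mean of $p$ and $S_\eta=\eta\varphi+O_L(\epsilon)$. Let $\cK$ be the compact set of these $\eta$. We extend $S_\eta-\eta\varphi$ to all $\eta\in I_2$ by linear interpolation. Separating the denominators $q\le Q$ from the others shows that, for every $Q\ge1$,
\begin{equation}\label{e:gaps}
\begin{gathered}
I_2\setminus\cK\text{ is covered by at most $C_0Q^2$ intervals of total length $\le C_0\gamma$}\\
\text{and by a set of measure $\le C_0/Q$.}
\end{gathered}
\end{equation}

Let $\bullet\in\{+,-,e\}$ stand for incident, reflected and exterior waves, and put $\nu_\pm=1$, $\nu_e=\nu$. For $S=\eta\varphi+\text{const}+O(\epsilon)$ and $r$ near $1$ define
\[
S^\bullet(r,\theta)=\cv_\varphi\big(S(\varphi)+\nu_\bullet r\sin(\theta-\varphi)\big),\qquad \xi^\bullet=\partial_rS^\bullet .
\]
The critical points $\varphi^+,\varphi^-,\varphi^e$ are those near $\theta-\alpha$, $\theta+\alpha$, $\theta-i\beta$. They are nondegenerate, and $\xi^+,\xi^-,\xi^e$ are near $\xi,-\xi,i\kappa$. Set
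\[
\sigma^\pm_\eta(\theta)=S_\eta^\pm(\rho(\theta),\theta),\qquad \sigma_\eta=\sigma^-_\eta,
\]
and define $W_\eta$ by \eqref{e:W}, using the critical point near $\varphi+i\beta$. By the implicit function theorem, on $\TT_{10}$,
\begin{equation}\label{e:phases}
\partial_\theta\sigma^\pm_\eta=\eta+O_L(\epsilon),\qquad
W_\eta=\eta\varphi-\xi+\eta\alpha+i\Psi+O_L(\epsilon).
\end{equation}
In particular, for real $\varphi$,
\begin{equation}\label{e:ImW}
c_0\le\Im W_\eta\le C_0,\qquad |\Im W_\eta-\Im W_{\eta'}|\le C_0|\eta-\eta'| .
\end{equation}
The transform \eqref{e:W} inverts $S\mapsto S^e|_{\partial\Omega}$. Also, $\partial_\theta\sigma^\pm_\eta$ is the scalar product of $\ee_{\varphi^\pm}$ with the velocity of the boundary curve, so the law of reflection applies when $\eta\in\cK$. Hence
\begin{equation}\label{e:snell}
W_\eta^e|_{\partial\Omega}=\sigma_\eta\quad(\eta\in I_2),\qquad
\sigma_\eta^+-\sigma^-_\eta=\ell_\eta\in\mathbb R\ \text{ is constant}\quad(\eta\in\cK).
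\end{equation}

To first order the exponent is explicit, as in the formal theory of \cite{Cr,WC}.

\begin{prop}\label{p:first}
For $\eta\in\cK$ with rotation angle $\omega$, we have in $C^2(\mathbb R/2\pi\ZZ)$
\[
\Im W_\eta=\Psi-\kappa\hat f_0+\sum_{j\ne0}\Big(\xi\cot\tfrac{j\omega}2\,\sinh j\beta-\kappa\cosh j\beta\Big)\hat f_je^{ij\varphi}+O(\epsilon^2).
\]
\end{prop}

\begin{proof}
Write $S_\eta=\eta\varphi+s$. The first variation of a critical value is the variation of the function at the critical point, so on $\TT_{10}$
\[
\sigma^\pm_\eta=\eta\theta\pm(\xi-\eta\alpha)\pm\xi f(\theta)+s(\theta\mp\omega/2)+O(\epsilon^2).
\]
By \eqref{e:snell} and the Diophantine condition, $\hat s_j=\xi\hat f_j/(i\sin\frac{j\omega}2)$ for $j\neq0$, modulo a function which is $O(\epsilon^2)$ on $\TT_9$. The first variation of $\sigma_\eta$ therefore has coefficients $-i\xi\cot\frac{j\omega}2\,\hat f_j$, and that of $W_\eta$ has coefficients $-i(\xi\cot\frac{j\omega}2+\kappa)e^{-j\beta}\hat f_j$. The imaginary part of its mean is $-\kappa\hat f_0$. Taking imaginary parts gives the formula.
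\end{proof}

For $f=t\cos2\theta$ we get $\Im W_\eta=\Psi-t\kappa(\nu^{-2}-1)\cos2\varphi+O(t^2)$. The minima are nondegenerate, so \eqref{e:quad} follows from \eqref{e:width} by Laplace's method.

\section{A general argument}\label{s:gen}

We shall have to locate a resonance with an error much smaller than its width. This is possible where the spectrum of a reference operator is not too crowded. Let $P^\sharp$ be the Dirichlet realization of $P$ in $B(0,6)$. Below we use Debye's expansions \cite[\S8.4]{Wa} and two consequences of Nicholson's formula \cite[\S13.74]{Wa}: for $m\ge1$ and $x>0$, $|H^{(1)}_m(x)|$ decreases in $x$, and $x|H_m^{(1)}(x)|^2\ge2/\pi$.

\begin{prop}\label{p:gen}
Let $\lambda_0$ be large and real, and suppose that $P^\sharp$ has at most $M$ eigenvalues within $\lambda_0^{-5}$ of $\lambda_0^2$. Then there are resonances $\lambda_1,\dots,\lambda_n$, $0\le n\le32M$, such that
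\[
\|\chi R(\lambda)\chi\|\le\lambda_0^{C}\prod_{j=1}^n|\lambda-\lambda_j|^{-1}\qquad\text{for }|\lambda-\lambda_0|\le\lambda_0^{-17}.
\]
\end{prop}

\begin{proof}
Let $\Pi^\sharp$ be the spectral projector for those eigenvalues, and put $X=\chi\Pi^\sharp$ and $\widetilde P=P-iXX^*$. An outgoing solution of $(\widetilde P-\lambda^2)u=F=\chi F$ satisfies
\begin{equation}\label{e:LS}
u=R_0(\nu\lambda)(\mu^2F+V_\lambda u),\qquad V_\lambda=(1-\nu^2)\lambda^21_\Omega+i\mu^2XX^* .
\end{equation}
Here $R_0$ is the free resolvent. For $|\Im\lambda|\le1$ its cutoffs are $O(|\lambda|^{j-1})$ from $L^2$ to $H^j$, $j=0,1$.

Take $\lambda=\lambda_0$, $\|\chi u\|=1$ and $\|F\|=y\le1$. Then $\|u\|_{H^j(B(0,6))}\le C\lambda_0^{j+1}$. For $r\ge2$ write $u=\sum u_mH_m^{(1)}(\nu\lambda_0r)e^{im\theta}$. Green's formula gives
\[
\|X^*u\|^2+4\sum|u_m|^2\le y .
\]
On $4\le r\le5$ the Hankel functions with $|m|\le3\nu\lambda_0$ are bounded. The others are smaller by a factor $Ce^{-c|m|}$ than at $r=2$. So $\|u\|_{H^1(4<r<5)}\le C\lambda_0y^{1/2}+Ce^{-c\lambda_0}$. If $\chi_1\in C_c^\infty(B(0,5))$ equals $1$ on $B(0,4)$, then $(P^\sharp-\lambda_0^2)\chi_1u$ obeys the same bound in $L^2$. Therefore
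\[
1=\langle\chi_1u,\chi u\rangle\le\|(1-\Pi^\sharp)\chi_1u\|+\|\chi_1u\|\,\|X^*u\|\le C\lambda_0^6y^{1/2}+o(1).
\]

By Fredholm theory, the cutoff resolvent $\widetilde R(\lambda)$ of $\widetilde P$ exists at $\lambda_0$ and has norm $O(\lambda_0^{12})$. With $K=\chi R_0(\nu\lambda)V_\lambda$ we have $(1-K)^{-1}=1+\widetilde R\mu^{-2}V_\lambda=O(\lambda_0^{14})$ at $\lambda_0$, and $\partial_\lambda K=O(\lambda_0)$. Hence $\widetilde R$ is holomorphic and $O(\lambda_0^{13})$ for $|\lambda-\lambda_0|\le2\lambda_0^{-16}$.

On the range of $\Pi^\sharp$ put $Z=1+iX^*\widetilde RX$. Then
\[
\chi R\chi=\widetilde R-i\widetilde RXZ^{-1}X^*\widetilde R,\qquad Z^{-1}=1-iX^*RX .
\]
So zeros of $\det Z$ are resonances and $|\det Z|\le\lambda_0^{14M}$. At $\lambda_*=\lambda_0+i\lambda_0^{-17}$, self-adjointness of $P$ gives $|\det Z|\ge\lambda_0^{-17M}$. By Jensen's formula there are at most $32M$ zeros $\lambda_j$ in the disc $D(\lambda_*,4\lambda_0^{-17})$. Dividing by their Blaschke product and using Harnack's inequality gives $|\det Z|\ge\lambda_0^{-C}\prod|\lambda-\lambda_j|$ on $D(\lambda_*,2\lambda_0^{-17})$. Cramer's rule finishes the proof.
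\end{proof}

\section{A reflection matrix}\label{s:matrix}

We treat the frequency intervals $[nT,(n+1)T]$ one at a time. We choose $1/h$ in this interval and write $\lambda=1/h+\tau$, with $\tau\in\mathbb C$, $|\tau|<4T$.

Let $J$ be an interval of integers. Call $k\in J$ \emph{good} if $hk\in\cK$, and \emph{bad} otherwise. Call an edge $\{k,k+1\}$ \emph{active} if it belongs to a run of at least $h^{-1/4}$ consecutive edges all of whose endpoints are good. For $k,l\in\ZZ$ let $d(k,l)$ be the number of active edges between $k$ and $l$.

\begin{lemm}\label{l:sites}
For large $n$ we can choose $h$ and $J$, independently of $\nu$, with the following properties. The convex hull of $hJ$ lies between $I_1$ and $I_2$. The first and last edges of $J$ are active. There are at most $C_0\gamma/h$ bad sites and inactive edges in $J$.
\end{lemm}

\begin{proof}
Use \eqref{e:gaps} with $Q=n^{1/3}$. Averaging over $1/h\in[nT,(n+1)T]$, we find $h$ for which only $O(h^{-2/3})$ of the points $hk$ fall in the set of measure $C_0/Q$. The bad sites of $\ZZ\cap h^{-1}I_2$ then number at most $C_0\gamma/h$ and form $O(h^{-2/3})$ runs. Short runs of good sites contain $O(h^{-2/3-1/4})$ edges in all. Since $\gamma$ is small, both components of $I_2\setminus I_1$ contain active edges, and we let $J$ end at the outer ends of their runs.
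\end{proof}

Two consequences will be used:
\begin{equation}\label{e:d}
\begin{gathered}
\text{if $k$ is bad and $l\notin J$, then }d(k,l)\ge h^{-1/4};\\
\text{if $k,l$ are both bad, then $d(k,l)=0$ or }d(k,l)\ge h^{-1/4}.
\end{gathered}
\end{equation}

For $g=\sum\hat g_me^{im\varphi}$ let $\Pi g$ be the part of the series with $hm\in I_3$, and put
\[
U^\bullet g=h^{-1/2}\sum_{hm\in I_3}\hat g_mH_m^\bullet e^{im\theta},
\]
where $H^+_m=H^{(1)}_m(\lambda r)$, $H^-_m=H_m^{(2)}(\lambda r)$ and $H^e_m=H_m^{(1)}(\nu\lambda r)$. These are exact solutions of Helmholtz equations. The function $U^eg$ is outgoing, and
\begin{equation}\label{e:herglotz}
U^+g+U^-g=\pi^{-1}h^{-1/2}\int_0^{2\pi}e^{i\lambda x\cdot\ee_\varphi}\,\Pi g(\varphi)\,d\varphi
\end{equation}
is smooth at the origin. The transmission conditions say that the Cauchy data
\[
\cC u=(u,-ih\partial_ru)|_{r=\rho(\theta)}
\]
taken from the two sides agree.

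\begin{lemm}\label{l:wkb}
There is $r_0\in(0,1/2)$ with the following property. Let $\eta=hk\in I_2$, let $S=\eta\varphi+\mathrm{const}+O(\epsilon)$ on $\TT_5$, and let $b$ be holomorphic on $\TT_5$ with $|b|\le1$. Then for $\theta\in\TT_4$, complex $|r-1|<r_0$ and every $q$,
\[
U^\bullet(be^{iS/h})=e^{iS^\bullet/h}\Big(\sum_{j<q}h^jL_j^\bullet b+O(h^q)\Big).
\]
Here $L^\bullet_jb$ is a combination of derivatives of $b$ at $\varphi^\bullet$ with holomorphic coefficients, and $L_0^\bullet b=t^\bullet b(\varphi^\bullet)$, where $t^\bullet$ is a nonzero constant times $e^{i\tau r\xi^\bullet}(r\xi^\bullet-S''(\varphi^\bullet))^{-1/2}$.
\end{lemm}

\begin{proof}
We may assume that the constant in $S$ is zero. For $g=be^{iS/h}$, shifting the contour gives
\begin{equation}\label{e:coeff}
|\hat g_me^{im\theta}|\le|e^{ik\theta}|\,e^{-a|m-k|+C\epsilon/h},\qquad\theta\in\TT_4 .
\end{equation}
We have $H^\bullet_m=\pm\frac1{\pi i}\int_\Gamma e^{\nu_\bullet\lambda r\sinh t-mt}dt$, where $\Gamma$ runs from $-\infty$ to $\infty\pm\pi i$ and the lower signs are for $\bullet=-$. Take for $\Gamma$ Debye's contour for the phase $\nu_\bullet\sinh t-\eta t$ \cite[\S\S8.31--8.32]{Wa}. The real part of this phase has a unique maximum $F_0$ on $\Gamma$, at the nondegenerate saddle $\pm i\alpha$ or $-\beta$. Outside a short arc $\Gamma_0$ through the saddle it is at most $F_0-c_0(1+|\sinh t|)$.

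It follows that if $c_1$ and $r_0$ are small and $|m-k|\le c_1/h$, the integral over $\Gamma\setminus\Gamma_0$ is $O(e^{(F_0-c_0/2)/h})$. For every $m\in\ZZ$ the integral over $\Gamma_0$ is $O(e^{(F_0+C_0r_0)/h+C_0|m-k|})$. The same bound holds for $H_m^\bullet$ when $hm\in I_3$, as is seen by using Debye's contour for $hm$.

Take $a>2C_0+1$ and $r_0\ll c_1$. By \eqref{e:coeff} we may drop the terms with $|m-k|>c_1/h$, replace $\Gamma$ by $\Gamma_0$, and then restore all $m\in\ZZ$. This gives
\[
U^\bullet g=\pm\frac{h^{-1/2}}{\pi i}\int_{\Gamma_0}e^{\nu_\bullet\lambda r\sinh t}g(\theta+it)\,dt+O\big(|e^{ik\theta}|e^{(F_0-c_2)/h}\big),
\]
with $c_2$ independent of small $r_0$. Since $|e^{iS^\bullet/h}|\ge|e^{ik\theta}|e^{(F_0-C_0r_0-C\epsilon)/h}$, the error is exponentially small relative to $e^{iS^\bullet/h}$. The phase in the integral is a small perturbation of Debye's, and the saddle point method gives the expansion.
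\end{proof}

For $k\in J$ we set
\[
g_k=b_ke^{iS_{hk}/h},\qquad\tilde g_k=\tilde b_ke^{iW_{hk}/h}.
\]
For bad $k$ we take $b_k=\tilde b_k=1$. For good $k$ the amplitudes come from the next lemma.

\begin{lemm}\label{l:amp}
For good $k$ there are $b_k,\tilde b_k$ and $\Theta_k$, holomorphic in $\varphi\in\TT_5$ and in $\tau$, such that on the real circle
\[
\cC\big(U^+g_k+e^{i\Theta_k}U^-g_k-U^e\tilde g_k\big)=O(h^\infty).
\]
We have $b_k=1+O(\epsilon+h)$ and $\tilde b_k=\tilde c_k(\tau)(1+O(\epsilon+h))$ with $|\tilde c_k|\asymp1$. With $\eta=hk$, and allowing derivatives in $(\tau,\nu)$,
\begin{equation}\label{e:Theta}
\Theta_k=\ell_\eta/h+2\tau\xi-2\arctan(\kappa/\xi)-\pi/2+O_L(\epsilon)+h\Theta^1+O(h^2),
\end{equation}
where $\Theta^1$ and its derivatives are continuous in $\eta\in\cK$.
\end{lemm}

\begin{proof}
By \eqref{e:snell} the three phases agree on the boundary, apart from the constant $\ell_\eta$. By Lemma~\ref{l:wkb}, $\cC U^\bullet$ acts on amplitudes as a formal series $\mathbf L^\bullet$ in $h$ with leading term $t^\bullet b(\varphi^\bullet)(1,\xi^\bullet)$. We solve
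\[
\mathbf L^+b+\zeta\mathbf L^-b=\mathbf L^e\tilde b
\]
for formal series $b,\tilde b,\zeta$. Use as variable the angle $\vartheta$ of $K_\omega$, so that the lines $\varphi^+$ and $\varphi^-$ correspond to $\vartheta$ and $\vartheta+\omega$. Regard $b$ and $\tilde b\circ\varphi^e$ as functions of $\vartheta$. The equation then involves only derivatives and the real shift by $\omega$.

Eliminating $\tilde b$ at leading order gives
\[
\zeta^{(0)}b^{(0)}(\vartheta+\omega)=\mathcal R(\vartheta)b^{(0)}(\vartheta),\qquad
\mathcal R=-\frac{t^+(\xi^+-\xi^e)}{t^-(\xi^--\xi^e)},
\]
and $-i\log\mathcal R=2\tau\xi-2\arctan(\kappa/\xi)-\pi/2+O_L(\epsilon)$. Let $\log\zeta^{(0)}$ be the mean of $\log\mathcal R$. Since $\omega$ is Diophantine, we can solve for $\log b^{(0)}=O(\epsilon)$. The first component of the equation gives $\tilde b^{(0)}$, which does not vanish because $\xi^+\neq\xi^-$.

At order $j$, the function $y=b^{(j)}/b^{(0)}$ must satisfy $y(\vartheta+\omega)-y(\vartheta)+\zeta^{(j)}/\zeta^{(0)}=$ a known function. This determines $\zeta^{(j)}$, then $y$ with mean zero, and then $\tilde b^{(j)}$. Each step costs an arbitrarily small part of the strip, so all terms are holomorphic for $|\Im\vartheta|<8a$. They are continuous in $\eta\in\cK$ and analytic in $(\tau,\nu)$. Truncate the series at an order tending to infinity slowly enough as $h\to0$, and put $b_k=b$, $\tilde b_k=e^{i\ell_\eta/h}\tilde b$ and $e^{i\Theta_k}=e^{i\ell_\eta/h}\zeta$.
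\end{proof}

Let $\mathscr A$ be the Banach algebra of matrices on $\ell^2(\ZZ)$ with the norm $\sum_je^{2a|j|}\sup_k|B_{k+j,k}|$.

\begin{lemm}\label{l:basis}
Let $\phi_k$, $k\in\ZZ$, be real on the real axis, with $\phi_k-k\theta$ holomorphic on $\TT_3$ and independent of $k$ beyond each end of $J$. Suppose that $|\phi_k'-\phi_l'-(k-l)|\le C\epsilon|k-l|$ on $\TT_3$. Then $(e^{i\phi_k})$ is a Riesz basis of $L^2(d\theta/2\pi)$, with Gram matrix $1+O(\epsilon)$ in $\mathscr A$. If $y_k$ are holomorphic on $\TT_3$, the matrix of $(y_ke^{i\phi_k})$ in this basis has $\mathscr A$-norm at most $C\sup|y_k|$.
\end{lemm}

\begin{proof}
Moving the contour towards $\Im\theta=3a\operatorname{sgn}(k-l)$ gives
\begin{equation}\label{e:shift}
|\langle y_ke^{i\phi_k},e^{i\phi_l}\rangle|\le\sup|y_k|\,e^{-(3a-C\epsilon)|k-l|}.
\end{equation}
Up to a constant factor of modulus one, $e^{i(\phi_k-\phi_l)}=e^{i(k-l)\theta}(1+O(\epsilon|k-l|e^{C\epsilon|k-l|}))$ on $\TT_3$. So for $y_k=1$ and $k\ne l$ we gain a factor $C\epsilon|k-l|$ in \eqref{e:shift}. This proves the claim on the Gram matrix.

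The same holds for $\phi_k^s=k\theta+s(\phi_k-k\theta)$, $0\le s\le1$. The operators $\delta_k\mapsto e^{i\phi_k^s}$ are thus uniformly bounded below. They are norm continuous in $s$, and the one with $s=0$ is onto. Hence all are onto. The last claim follows from \eqref{e:shift} on inverting the Gram matrix in $\mathscr A$.
\end{proof}

The lemma applies to $S_{hk}/h$ and, by \eqref{e:phases}, to $\sigma^\pm_{hk}/h$, extended from $J$ to $\ZZ$ as indicated. Let $(e_k)$ be the basis obtained from $\sigma^-$. For $k\in J$ put
\[
E^\pm\delta_k=\cC U^\pm g_k,\qquad E^e\delta_k=\cC U^e\tilde g_k,
\]
and for $k\notin J$ put $E^-\delta_k=(e_k,0)$ and $E^e\delta_k=(0,e_k)$.

By Lemma~\ref{l:wkb} and \eqref{e:snell}, for $k\in J$ the functions $E^-\delta_k/e_k$ and $E^e\delta_k/e_k$ are within $O(\epsilon+h)$ of constant vectors on $\TT_3$. These vectors have size $\asymp1$ and are parallel to $(1,-\xi)$ and $(1,i\kappa)$. By Lemma~\ref{l:basis} the pair $(E^-,E^e)$, written in the basis $(e_k)$, has an inverse which is bounded in $\mathscr A$. We can therefore define the reflection and transmission matrices $\cM,\cT:\ell^2(J)\to\ell^2(\ZZ)$ by the exact equation
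\begin{equation}\label{e:MT}
E^++E^-\cM=E^e\cT .
\end{equation}
They are holomorphic in $\tau$. Write $\cM_J=1_J\cM$. Let $\Xi$ be the diagonal matrix with entries $\xi(hk)$ on $J$ and $0$ elsewhere.

\begin{prop}\label{p:M}
For $|\tau|\le3T$ the following hold.

{\rm(i)} If $|G(k)-G(l)|\le2a\,d(k,l)$ for all $k,l$, then $\|e^G\cM e^{-G}\|+\|e^G\cT e^{-G}\|\le C$.

{\rm(ii)} If $2G$ is as in {\rm(i)} and $k$ is good, then $e^{G-G(k)}(\cM-e^{i\Theta_k})\delta_k$ and $e^{G-G(k)}(\cT-1)\delta_k$ are $O(h^\infty)$.

{\rm(iii)} $\partial_\tau\cM=i\Xi\cM+i\cM\Xi+O(\epsilon+h)$.

{\rm(iv)} For real $\tau$, $\cM_J^*\cQ\cM_J=\cQ+O(h^\infty)$, where $\cQ$ is the Gram matrix of $(g_k)_{k\in J}$. Both $\cQ-1$ and $\partial_\tau\cQ$ are $O(\epsilon+h)$.
\end{prop}

\begin{proof}
(i) Matrices bounded in $\mathscr A$ stay bounded on $\ell^2$ after conjugation by $e^G$. So it suffices to treat $Y_{lk}=\langle E^+\delta_k,e_l\rangle$. The matrix $Y$ is bounded on $\ell^2$, by Lemma~\ref{l:basis} for $\sigma^+$ and for $\sigma^-$. The entries of $e^GYe^{-G}-Y$ vanish unless $d(k,l)>0$, and in that case some good $j$ lies between $k$ and $l$. Let $\phi^\pm_k$ be the phases of the two bases. By \eqref{e:snell}, $\phi^+_j$ and $\phi^-_j$ have the same derivative, so
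\[
|(\phi_k^+-\phi^-_l)'-(k-l)|\le C\epsilon(|k-j|+|j-l|)=C\epsilon|k-l| .
\]
As in \eqref{e:shift}, $|Y_{lk}|\le Ce^{-(3a-1)|k-l|}$. Schur's test now bounds $e^GYe^{-G}-Y$.

(ii) For $G=0$ this is Lemma~\ref{l:amp}. In general use (i) and $\|e^Gy\|^2\le\|y\|\,\|e^{2G}y\|$.

(iii) By Lemmas~\ref{l:wkb}--\ref{l:basis}, up to errors $O(\epsilon+h)$ in norm, $E^\pm(\tau)=E^\pm(0)e^{\pm i\tau\Xi}$, and $E^e(\tau)$ is $E^e(0)$ times a diagonal matrix which is bounded with its inverse. Hence $\cM(\tau)=e^{i\tau\Xi}\cM(0)e^{i\tau\Xi}+O(\epsilon+h)$ for $|\tau|<4T$. Apply Cauchy's estimates.

(iv) The bounds on $\cQ$ follow from Lemmas~\ref{l:amp} and~\ref{l:basis} and Cauchy's estimates. By (i), (ii) and \eqref{e:d}, the rows of $\cM$ and $\cT$ outside $J$ contribute $O(h^\infty)$. For a unit vector $v$ put
\[
g=\sum_Jv_kg_k,\qquad g'=\sum_J(\cM v)_kg_k,\qquad\tilde g=\sum_J(\cT v)_k\tilde g_k .
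\]
By \eqref{e:MT}, the Cauchy data of $U^+g+U^-g'$ and of $U^e\tilde g$ differ by $O(h^\infty)$ in $L^2$. They are polynomially bounded in every Sobolev norm, so they differ by $O(h^\infty)$ in $H^1$ too. Thus the fluxes $\Im\int_{\partial\Omega}\bar u\,\partial_nu$ of these two functions differ by $O(h^\infty)$. Since $\lambda$ is real, each flux can be computed on a circle. By the Wronskian relation they equal $4h^{-1}(\|\Pi g\|^2-\|\Pi g'\|^2)$ and $4h^{-1}\|\Pi\tilde g\|^2$. The latter is exponentially small by \eqref{e:ImW}. Removing $\Pi$ causes an exponentially small error by \eqref{e:coeff}.
\end{proof}

\section{A localized solution}\label{s:loc}

We look for $v$ with $\cM v\approx v$, concentrated at one good site. First we make sure that no other site competes with it. A \emph{root} of a good site $k$ is a real $\tau\in[-2T,2T]$ with $\Re\Theta_k\in2\pi\ZZ$. By \eqref{e:Theta}, $\partial_\tau\Re\Theta_k=2\xi+O(\epsilon+h)$. By (ii) and (iv), $\Im\Theta_k=O(h^\infty)$ for real $\tau$.

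\begin{lemm}\label{l:good}
For almost every $\nu\in N$ and all large $n$, roots of different good sites are at least $h^5$ apart.
\end{lemm}

\begin{proof}
By \eqref{e:Theta}, $\partial_\nu\Re\Theta_k>0$. So each solution of $\Re\Theta_k=2\pi j$ is a root for an interval of $\nu$, and there it satisfies $d\tau/d\nu=-q_k$, where
\[
q_k(\tau,\nu)=\frac{\partial_\nu\Re\Theta_k}{\partial_\tau\Re\Theta_k}=\frac{\nu}{(1-\nu^2)\sqrt{\eta^2-\nu^2}}+q^0(\eta)+hq^1(\eta)+O(h^2),\qquad\eta=hk .
\]
Here $q^0$ has Lipschitz constant $C\epsilon$, and $q^1$ is uniformly continuous on $\cK$. The latter gives $h(q^1(hk)-q^1(hl))=o(h|k-l|)$, uniformly as $h\to0$. Hence $q_l-q_k\ge ch(k-l)$ for $k>l$.

Since $q_k$ is Lipschitz in $\tau$, the difference of a root of $k$ and a root of $l$ increases at speed at least $ch$ whenever its modulus is at most $h^2$. So its modulus is less than $h^5$ only on an interval of $\nu$ of length $O(h^4)$. There are $O(h^{-2})$ pairs of roots, and $h\asymp1/n$. The Borel--Cantelli lemma applies.
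\end{proof}

Let $\cM_b$ be the compression of $\cM$ to the bad sites.

\begin{lemm}\label{l:bad}
There is a set of at most $C_0T\gamma/h$ real numbers such that $\|(1-\cM_b(\tau))^{-1}\|\le Ch^{-5}$ whenever $\tau\in[-T,T]$ is at distance at least $h^5/3$ from this set.
\end{lemm}

\begin{proof}
List the good sites first. By (ii), modulo $O(h^\infty)$, $\cM_J$ is block upper triangular with diagonal blocks $\operatorname{diag}(e^{i\Theta_k})$ and $\cM_b$. Minimize both sides of (iv) over the good components of a vector. This gives $\cM_b^*\cQ_b\cM_b=\cQ_b+O(h^\infty)$, where $\cQ_b$ is the Schur complement of the good block in $\cQ$. Again $\cQ_b-1$ and $\partial_\tau\cQ_b$ are $O(\epsilon+h)$.

Let $\mathcal U(\tau)$ be the unitary factor in the polar decomposition of $\cQ_b^{1/2}\cM_b\cQ_b^{-1/2}$. The other factor is $1+O(h^\infty)$ and has bounded second derivative, so its first derivative is $O(h^\infty)$ as well. By (iii),
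\[
-i\,\mathcal U^*\partial_\tau\mathcal U=\mathcal U^*\Xi\,\mathcal U+\Xi+O(\epsilon+h).
\]
So the eigenphases of the analytic family $\mathcal U$ increase at speeds between $c_0$ and $3$. There are at most $C_0\gamma/h$ of them. The required set consists of the $\tau\in[-2T,2T]$ at which one of them lies in $2\pi\ZZ$.
\end{proof}

Fix $\nu$ as in Lemma~\ref{l:good}. Let $\tau_0$ be a root of $k$, and put $\lambda_0=1/h+\tau_0$. We call $\lambda_0$ \emph{admissible} if
\begin{itemize}
\item[(A)] $hk\in I$, and $d(k,l)\ge|k-l|/2$ for all $l\in J$;
\item[(B)] $nT+1\le\lambda_0\le(n+1)T-1$;
\item[(C)] $\tau_0$ is at distance at least $h^5/3$ from the set in Lemma~\ref{l:bad};
\item[(D)] $\lambda_0$ satisfies the hypothesis of Proposition~\ref{p:gen}.
\end{itemize}
Condition (A) says that, seen from $k$, the gaps are sparse at every scale. This is what excludes escape through the gaps.

\begin{lemm}\label{l:count}
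For large $\Lambda$ there are at least $(1-\delta)c_I\Lambda^2$ admissible $\lambda_0\le\Lambda-1$.
\end{lemm}

\begin{proof}
By Lemma~\ref{l:sites} and the Hardy--Littlewood maximal inequality, (A) fails for at most $C_0\gamma/h$ sites with $hk\in I$. Each remaining site is good, and has at least $(T-2)(\xi-C\epsilon-Ch)/\pi-1$ roots satisfying (B). The roots are $h^5$ apart, so each point of the set in Lemma~\ref{l:bad} excludes at most one. For each large $n$, (A)--(C) therefore hold for at least
\[
\frac{T}{\pi h}\Big(\int_I\xi\,d\eta-\frac{C_0}T-C_0\gamma-C\epsilon-o(1)\Big)
\]
roots. Summing over $n$, with $1/h\ge nT$, gives at least $(1-\delta/2)c_I\Lambda^2$.

The intervals $[\lambda_0^2-\lambda_0^{-5},\lambda_0^2+\lambda_0^{-5}]$ are disjoint for large $\lambda_0$. By min--max, $P^\sharp$ has at most $C_0\Lambda^2$ eigenvalues below $\Lambda^2$. So (D) excludes at most $C_0\Lambda^2/M+O(1)$ roots.
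\end{proof}

\begin{prop}\label{p:sol}
Let $\lambda_0$ be admissible, and put $\eta=hk$ and $B=as_0/5$. For $|\tau-\tau_0|\le h^6$ there are an outgoing $u\in H^2_{\rm loc}$, a number $z$, and $F,F'\in L^2$ supported in $B(0,3/2)$, all holomorphic in $\tau$, such that
\begin{equation}\label{e:sol}
(P-\lambda^2)u=zF+F',\qquad\|F'\|\le e^{-B/h},\qquad z=1-e^{i\Theta_k}+O(h^\infty).
\end{equation}
Moreover $u=U^+g+U^-g$ in $\Omega$ and $u=U^e\tilde g$ for $r\ge3/2$, where for real $\varphi$
\begin{equation}\label{e:dens}
\Pi g=e^{iS_\eta/h}(b_k+O(h^\infty)),\qquad\Pi\tilde g=e^{iW_\eta/h}(\tilde b_k+O(h^\infty)).
\end{equation}
The function $z$ has a single zero $\tilde\tau$, and $\tilde\tau=\tau_0+O(h^\infty)$. Put $\tilde\lambda=1/h+\tilde\tau$ and $R_1=2/\min N$. Then $\|\chi u(\tilde\tau)\|\asymp\|u(\tilde\tau)\|_{L^2(B(0,R_1))}\asymp1$ and
\begin{equation}\label{e:exact}
-\Im\tilde\lambda=\frac{1+O(h^\infty)}{\pi h\,\Re\tilde\lambda\,\|u(\tilde\tau)\|_{L^2(B(0,R_1))}^2}\int_0^{2\pi}|\tilde b_k|^2e^{-2\Im W_\eta/h}\,d\varphi .
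\end{equation}
\end{prop}

\begin{proof}
Let $G=a\,d(\cdot,k)$. If $l,l'$ are bad, then (i) with the weight $2a\,d(\cdot,l')$ gives $|\cM_{ll'}|\le Ce^{-2a\,d(l,l')}$. By \eqref{e:d}, conjugation by $e^G$ changes $\cM_b$ only by $O(h^\infty)$. Together with (i) and (ii) this yields
\[
e^G\cM_Je^{-G}=\begin{pmatrix}\operatorname{diag}(e^{i\Theta_l})&O(1)\\0&\cM_b\end{pmatrix}+O(h^\infty).
\]
By Lemmas~\ref{l:good} and~\ref{l:bad}, and since $|\tau-\tau_0|\le h^6$, we have $|1-e^{i\Theta_l}|\ge ch^5$ for good $l\ne k$, and $(1-\cM_b)^{-1}=O(h^{-5})$. So the compression of $1-e^G\cM_Je^{-G}$ to $J\setminus\{k\}$ has an inverse of norm $O(h^{-10})$. Outside the diagonal, its $k$-th column is $O(h^\infty)$. Hence there is a unique $v$ with $v_k=1$ and $(1-\cM_J)v=z\delta_k$ for some $z$. This $z$ is as in \eqref{e:sol}. With $w=\cT v$, (i) and (ii) give
\begin{equation}\label{e:decay}
e^G(v-\delta_k)=O(h^\infty),\qquad e^G(w-\delta_k)=O(h^\infty),\qquad e^G\cM v=O(1).
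\end{equation}
The claim about $\tilde\tau$ follows from Rouch\'e's theorem.

Put $g=\sum_Jv_lg_l$ and $\tilde g=\sum_Jw_l\tilde g_l$. By (A) and \eqref{e:decay}, $|w_l-\delta_{kl}|\le O(h^\infty)e^{-a|l-k|/2}$ on $J$. By \eqref{e:ImW}, $|\tilde g_l|\le Ce^{C_0|l-k|}|e^{iW_\eta/h}|$ for real $\varphi$. By \eqref{e:coeff}, $\Pi$ changes each $g_l$ and $\tilde g_l$ by an exponentially small relative error. Since $a>2C_0+2$, we obtain \eqref{e:dens}.

By \eqref{e:MT}, the jump of the Cauchy data is
\[
(j_0,j_1):=\cC(U^+g+U^-g-U^e\tilde g)=zE^-\delta_k+\big(E^e1_{J^c}w-E^-1_{J^c}\cM v\big).
\]
Outside $J$ we have $G\ge as_0/(2h)$, by (A). So the term in parentheses is $O(e^{-as_0/(2h)})$ in $L^2$. It is polynomially bounded in $H^4$, because the other two terms are. Hence it is $O(h^{-C}e^{-as_0/(4h)})$ in $H^2$. Define $u$ to be $U^+g+U^-g$ in $\Omega$, and outside $\Omega$ to be
\[
U^e\tilde g+\chi_0(r-\rho)\big(j_0+ih^{-1}(r-\rho)j_1\big),
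\]
where $\chi_0\in C_c^\infty(-\frac14,\frac14)$ equals $1$ near $0$. Then $u\in H^2_{\rm loc}$ and \eqref{e:sol} holds.

We now estimate $u$. Since $|\Im\lambda|\le h^6$, the Hankel functions below differ from their values at $\Re\lambda$ by a factor $1+O(|\Im\lambda|)$. For $r_1=1\pm\epsilon$ and $hm\in I_3$, Debye's expansions give $\int_0^{r_1}|J_m(\lambda r)|^2r\,dr\asymp h$. So $\|u\|_{L^2(\Omega)}\asymp\|\Pi g\|\asymp1$. The phase $W_{hl}^e$ is real on $\partial\Omega$ and $\Im\xi^e\ge c$. Thus Lemma~\ref{l:wkb} gives $|U^e\tilde g|\le Ce^{-c(r-\rho)/h}$ for $\rho\le r\le1+r_0/2$. As $|H_m^{(1)}|$ decreases,
\begin{equation}\label{e:out}
\|U^e\tilde g(r,\cdot)\|_{L^2(d\theta)}\le Ce^{-c/h},\qquad 1+r_0/2\le r\le R_1 .
\end{equation}
This proves the claims on the norms.

Finally apply Green's formula in $B(0,R_1)$ at $\tau=\tilde\tau$. The circle $r=R_1$ lies beyond all turning points, and $\Im\tilde\lambda=O(h^\infty)$. So the Wronskian relation gives
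\[
-\Im(\tilde\lambda^2)\,\|u\|^2_{L^2(B(0,R_1))}=\frac{2+O(h^\infty)}{\pi h}\int_0^{2\pi}|\Pi\tilde g|^2d\varphi+O(e^{-B/h}).
\]
By \eqref{e:dens} and \eqref{e:ImW}, the integral is at least $ce^{-2C_0/h}$. For large $a$ this yields \eqref{e:exact}.
\end{proof}

\section{Widths and resolvent bounds}\label{s:main}

We now combine Propositions~\ref{p:gen} and~\ref{p:sol}.

\begin{thm}\label{t:1}
Let $N\subset(0,1)$ and $I\subset(\max N,1)$ be compact intervals, and let $\delta>0$. There are $A,\epsilon>0$ with the following property. Let $f$ be $2\pi$-periodic, real on the real axis, and holomorphic with $|f|\le\epsilon$ for $|\Im\theta|<A$. Then for almost every $\nu\in N$ there are a set $\mathscr Z$ of resonances of \eqref{e:P} and a map $\mathscr Z\ni\lambda\mapsto\eta\in\cK\cap I$ such that:

{\rm(a)} $\#\{\lambda\in\mathscr Z:\Re\lambda\le\Lambda\}\ge(1-\delta)c_I\Lambda^2$ for all large $\Lambda$.

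{\rm(b)} Each $\lambda\in\mathscr Z$ is attached to the invariant curve with action $\eta$. That is, some sum of generalized resonant states, belonging to resonances within $e^{-\Re\lambda}|\Im\lambda|$ of $\lambda$, is equal in $L^2(\Omega)$ to
\[
(\Re\lambda)^{1/2}\int_0^{2\pi}e^{i\Re\lambda\,(x\cdot\ee_\varphi+S_\eta(\varphi))}\,b(\varphi)\,d\varphi+O(|\lambda|^{-\infty}),
\]
where $|b|\asymp1$, the derivatives of $b$ are bounded, and the integrand is periodic.

{\rm(c)} Each $\lambda\in\mathscr Z$ satisfies
\[
-\Im\lambda\asymp\int_0^{2\pi}e^{-2\Re\lambda\,\Im W_\eta(\varphi)}\,d\varphi .
\]
The implied constants do not depend on $\lambda$.
\end{thm}

\begin{proof}
Take $A=100a$ and a large admissible $\lambda_0$. Let $B_1=2C_0+3$, with $C_0$ from \eqref{e:ImW}, and take $a$ so large that $B\ge(32M+2)B_1$. Choose a circle centered at $\tilde\lambda$, with radius between $\frac12e^{-B_1/h}$ and $e^{-B_1/h}$, which stays at distance $e^{-B_1/h}/(200M)$ from the points $\lambda_j$ of Proposition~\ref{p:gen}. On this circle $\|\chi R\chi\|\le h^{-C}e^{32MB_1/h}$, and $|z|$ is comparable to the radius.

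Since $u$ is outgoing, \eqref{e:sol} gives $u/z=RF+RF'/z$. Integrating over the circle,
\[
\frac{\chi u(\tilde\tau)}{z'(\tilde\tau)}=\chi\sum\operatorname{Res}\big(R(\lambda)F\big)+O(e^{-B_1/h}),
\]
where the sum is over the enclosed poles. The left side has norm $\asymp1$, so there is at least one pole. We put one of them, $\lambda$, in $\mathscr Z$, with $\eta=hk$. By \eqref{e:exact}, all the enclosed poles are within $e^{-2/h}|\Im\tilde\lambda|$ of $\tilde\lambda$.

Since $|\Re\lambda-1/h|\le2T$ and $|\tilde b_k|\asymp1$, (c) follows from \eqref{e:exact}. The residues are generalized resonant states, so (b) follows from \eqref{e:herglotz} and \eqref{e:dens}. Different admissible $\lambda_0$ are at least $ch^5$ apart and so give different resonances. Lemma~\ref{l:count} gives (a).
\end{proof}

The same solutions describe the resolvent on the real axis.

\begin{thm}\label{t:2}
In the setting of Theorem~\ref{t:1}, let $\lambda\in\mathscr Z$ be large. There is $F_0$, supported in $B(0,2)$, with $\|F_0\|\le C|\lambda|\,|\Im\lambda|$, such that $u_0=R(\Re\lambda)F_0$ has $\|\chi u_0\|\asymp1$ and, as $r\to\infty$,
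\[
u_0(r\ee_\varphi)=r^{-1/2}e^{i\nu r\Re\lambda}\big(u_\infty(\varphi)+o(1)\big),\qquad|u_\infty(\varphi)|\asymp e^{-\Re\lambda\,\Im W_\eta(\varphi)},
\]
uniformly in $\varphi$. The bounds \eqref{e:lower} hold. In particular both norms in \eqref{e:lower} are at least $e^{c\Re\lambda}$.
\end{thm}

\begin{proof}
Let $\tau_1=\Re\lambda-1/h$, so that $|\tau_1-\tilde\tau|\le2|\Im\lambda|$. Take $\chi_2\in C_c^\infty(B(0,2))$ equal to $1$ near $\overline{B(0,3/2)}$, and put
\[
u_0=\chi_2u(\tilde\tau)+(1-\chi_2)u(\tau_1).
\]
This function is outgoing at the frequency $\Re\lambda$, so $u_0=R(\Re\lambda)F_0$ with
\[
F_0=\big(\tilde\lambda^2-(\Re\lambda)^2\big)\chi_2u(\tilde\tau)+F'(\tilde\tau)+[P,\chi_2]\big(u(\tilde\tau)-u(\tau_1)\big).
\]
By \eqref{e:out}, elliptic regularity and Cauchy's estimates in $\tau$, the last term is $O(e^{-c/h}|\Im\lambda|)$. So is $F'$. This proves the bound on $F_0$ and the first part of \eqref{e:lower}.

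The asymptotics of Hankel functions at infinity show that $u_\infty$ is $\Pi\tilde g$, taken at $\tau_1$, times a constant of size $\asymp1$. Now use \eqref{e:dens}. Finally, $x|H_m^{(1)}(x)|^2\ge2/\pi$ gives $\|\psi u_0\|^2\ge c\|\Pi\tilde g\|^2\asymp|\Im\lambda|$, which is the second part of \eqref{e:lower}. The last claim follows from Theorem~\ref{t:1}(c) and \eqref{e:ImW}.
\end{proof}

\noindent\textbf{Remarks.}
1. The shapes in Theorem~\ref{t:1} fill a ball in a space of analytic functions. So the exponential growth allowed by \cite{Be} occurs for an open set of analytic cavities, for almost every $\nu\in N$.

\noindent
2. Let $e$ be the total field produced by the plane wave $e^{-i\nu\Re\lambda\,x\cdot\ee_\varphi}$. By reciprocity, $|u_\infty(\varphi)|\asymp|\lambda|^{-1/2}|\int F_0e\,\mu^2dx|$. Hence
\[
\|\chi e\|\ge c|\lambda|^{-1/2}|\Im\lambda|^{-1}e^{-\Re\lambda\,\Im W_\eta(\varphi)} .
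\]
Since $\Im W_\eta=\Psi+O(\epsilon)$, plane waves from every direction are exponentially amplified at the frequencies $\Re\lambda$, $\lambda\in\mathscr Z$.

\end{document}
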